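\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cyc}{cyc}

\begin{document}

\title[Mixing Times for the Blume-Capel Model on Arbitrary Graphs]{Mixing Times for the Blume-Capel Model on Arbitrary Graphs: A Sharp Threshold at the Tricritical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60J10; Secondary 60K35, 82B20, 68W20}


\begin{abstract}
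We study how the order of a phase transition governs mixing times beyond the complete graph. For the Blume-Capel model with single-spin weight $e^{-\beta s^2}$, we prove that the mean-field tricritical value $\beta_c=\log 4$ is a sharp threshold on the class of all finite graphs. For $\beta\le\beta_c$, the Glauber dynamics supplemented by Swendsen-Wang moves mixes in polynomial time on every graph, for all ferromagnetic couplings, and the partition function has a fully polynomial randomized approximation scheme. The Glauber dynamics alone mixes in polynomial time whenever the susceptibility and the total coupling at each site are bounded. For $\beta>\beta_c$ both mixing statements fail, and approximating the partition function is \#BIS-hard. The result on cluster moves holds for every finitely supported even spin law whose even moments, divided by the Gaussian ones, form a log-concave sequence. This extends the theorems of Jerrum-Sinclair and Guo-Jerrum to all such ferromagnets, including those with the Lee-Yang property and others without it.
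\end{abstract}

\maketitle

\section{Introduction}

A Gibbs measure is usually sampled by running a Markov chain, and the mixing time says how long the run must be. A phase transition can make this time exponentially large. One would like to know which transitions do so, and when a better chain can remove the slowdown.

On the complete graph the answer depends on the order of the transition. For the Ising model, the Glauber dynamics slows down at the critical point \cite{LLP}. Kovchegov, Otto and Titus \cite{KOT} studied the Blume-Capel (BC) model, whose spins $s\in\{-1,0,1\}$ have a priori weight $e^{-\beta s^2}$. Its mean-field transition is continuous for $\beta\le\beta_c=\log4$ and discontinuous for $\beta>\beta_c$ \cite{EOT}. They showed that slow mixing begins at the equilibrium transition in the first case, and strictly before it in the second. The mean-field Potts model behaves as in the second case \cite{CDL}.

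On arbitrary graphs, the Ising and Potts models lie on opposite sides. Jerrum and Sinclair \cite{JS} gave a fully polynomial randomized approximation scheme (FPRAS) for the ferromagnetic Ising partition function. Guo and Jerrum \cite{GuoJ} proved that the Swendsen-Wang dynamics mixes in polynomial time at all temperatures; see \cite{FGW} for external fields and \cite{FGZ} for a much faster sampler. For the Potts model with three or more states, the first-order transition makes this dynamics slow \cite{GoreJ}. It also makes approximation \#BIS-hard \cite{GolJ}, that is, as hard as approximately counting independent sets in bipartite graphs, a problem conjectured to have no FPRAS \cite{DGGJ}.

This suggests that first-order transitions are the real obstruction, and the BC model is the natural test. The Ising algorithms carry over to spins that can be assembled from Ising spins \cite{Gri}, which covers the BC model for $\beta\le\log2$ (see also \cite{GKP}). For $\beta>\log 2$ the Lee-Yang property fails, so no such assembly exists, and we know of no earlier polynomial-time algorithm on general graphs.

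In this paper we prove that the mean-field tricritical point is the exact threshold on the class of all graphs. Let $n$ be the number of sites and $L$ the largest total coupling at a site.
\begin{enumerate}
\item For $\beta\le\log4$, the Glauber dynamics with Swendsen-Wang moves mixes in time polynomial in $n$ and $L$, on every graph, for all nonnegative couplings and fields. Hence there is an FPRAS (Theorem \ref{thm:main} and Corollary \ref{cor:fpras}).
\item For $\beta\le\log4$ and bounded $L$, the Glauber dynamics alone mixes in polynomial time in zero field whenever the susceptibility is bounded. In a positive field it reaches equilibrium from the all-plus state in polynomial time, with no further condition (Theorem \ref{thm:glauber}).
\item For $\beta>\log4$, each of these mixing statements fails, and approximating the partition function is \#BIS-hard (Theorems \ref{thm:slow} and \ref{thm:hard}).
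\end{enumerate}
Statement (1) is proved for every finitely supported spin law that is ultra sub-Gaussian in the sense of Nayar and Oleszkiewicz \cite{NO}. We do not claim that this condition is necessary for laws with more than three atoms, and we have not optimized the exponents.

The aggregate path coupling of \cite{KOT} compares a chain with a stationary copy and asks for contraction only in total. We use a criterion in the same spirit, which Feng, Guo and Zhang \cite{FGZ} applied to the Ising random-cluster model. It reduces rapid mixing to a bound on the covariance of one observable with every increasing function. Our main new ingredient is such a bound for the absolute values of the spins (Theorem \ref{thm:cov}). It comes from a random walk expansion of the kind introduced by Brydges, Fr\"ohlich and Spencer \cite{BFS}, in which each visit replaces the spin law at a site by its zero-bias transform \cite{GR}. The key fact is that, for ultra sub-Gaussian spins, such a visit makes all other absolute values stochastically smaller.

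Section \ref{sec:model} defines the model, and Section \ref{sec:dyn} defines the dynamics and gives the contraction criterion. The covariance bound is proved in Section \ref{sec:cov}. Sections \ref{sec:cluster} and \ref{sec:single} prove rapid mixing with and without cluster moves. Section \ref{sec:slow} treats the discontinuous region.

\section{The Blume-Capel Model on a Graph} \label{sec:model}

Let $V$ be a set of $n$ sites, with couplings $J_{uv}=J_{vu}\ge0$, $J_{vv}=0$, and fields $h_v\ge0$. The edges are the pairs with $J_{uv}>0$. Put
\[ L=\max_{v\in V}\Big(h_v+\sum_uJ_{uv}\Big), \]
and let $m$ be the number of edges plus the number of sites with $h_v>0$. A \emph{spin law} is an even probability measure $\rho$ whose support is a finite subset of $[-1,1]$ containing $\pm1$. The Gibbs measure is
\[ \mu(s)=\frac1Z\exp\Big(\sum_{\{u,v\}}J_{uv}s_us_v+\sum_vh_vs_v\Big)\prod_v\rho(s_v). \]
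The BC model has $\rho=\rho_\beta$, where $\rho_\beta(s)\propto e^{-\beta s^2}$ on $\{-1,0,1\}$ and $\beta>0$. The model of \cite{KOT} is the case $J_{uv}=2\beta K/n$, $h=0$, up to a diagonal term that changes weights by a bounded factor. In zero field the \emph{susceptibility} is $\chi=\max_x\sum_y\E[s_xs_y]$.

Define
\[ b_k=\frac{1}{(2k-1)!!}\int s^{2k}\,d\rho\qquad(k\ge0), \]
with $(-1)!!=1$. The law $\rho$ is \emph{ultra sub-Gaussian} if
\begin{equation}\label{eq:usg}
b_k^2\ge b_{k-1}b_{k+1}\qquad\text{for all }k\ge1.
\end{equation}
This holds for the Ising law. By Newton's inequalities it holds whenever $\int e^{ts}d\rho$ has only imaginary zeros, which is the Lee-Yang property \cite{HNT}. For $\rho_\beta$, every even moment of positive order equals $a=2/(2+e^\beta)$. So \eqref{eq:usg} is automatic for $k\ge2$, and for $k=1$ it reads $a^2\ge a/3$. Thus \emph{$\rho_\beta$ is ultra sub-Gaussian exactly when $\beta\le\log4$}.

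We use two published results on the BC model. The first is the GHS inequality, due for this model to Ellis, Monroe and Newman \cite{EMN}. The second describes the first-order transition point \cite[Theorem 3.8]{EOT}.

\begin{thm}\label{thm:ghs}
For the BC model with $\beta\le\log4$ and $J,h\ge0$, the joint third cumulant of $s_x,s_y,s_z$ is nonpositive for all sites $x,y,z$, distinct or not.
\end{thm}

\begin{thm}\label{thm:eot}
Let $\beta>\log4$, and let $\Lambda^*$ be the Cram\'er rate function of $\rho_\beta$. There are $\kappa_*>0$ and $z\in(0,1)$ such that $I(x)=\Lambda^*(x)-\kappa_*x^2/2$ is nonnegative on $[-1,1]$ and vanishes exactly at $0$ and $\pm z$.
\end{thm}

We also use the following standard facts. Throughout, ``increasing'' and ``decreasing'' are meant in the weak sense. By Griffiths' inequalities, monomials in the spins have nonnegative means and covariances. By the FKG inequality, if a density with respect to a product measure on a product of totally ordered sets is log-supermodular (the \emph{lattice condition}), then increasing functions are positively correlated \cite{KR}. In that case, multiplying the density by an increasing function gives a stochastically larger measure.

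Finally, consider an Ising model with couplings $K_e>0$ and fields $c_u$. Put $\theta_e=\tanh K_e$, and let $B_\theta$ be the law of the random edge set containing each $e$ independently with probability $\theta_e$. For an edge set $\omega$, let $\cyc(\omega)$ be the dimension of its cycle space. Writing $e^{K\sigma\sigma'}=\cosh K\,[(1-\theta)+\theta(1+\sigma\sigma')]$ and averaging over uniform signs gives
\begin{equation}\label{eq:fk}
\E_\sigma\, e^{\sum K_{uv}\sigma_u\sigma_v+\sum c_u\sigma_u}
=\prod_e\cosh K_e\ \sum_\omega B_\theta(\omega)\,2^{\cyc(\omega)}\prod_C\cosh c(C).
\end{equation}
Here $C$ ranges over the components of $\omega$, and $c(C)=\sum_{u\in C}c_u$. For $c=0$, the measure $\phi\propto B_\theta2^{\cyc}$ is the random-cluster measure, and it satisfies the lattice condition. In the Edwards-Sokal coupling, each edge with equal spins is open with probability $1-e^{-2K_e}$. The open edges then have law $\phi$, and given them the components carry independent uniform signs.

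\section{Glauber Dynamics and Mixing Times} \label{sec:dyn}

A step of the \emph{Glauber dynamics} picks a uniform site $v$ and resamples $s_v$ from $\mu$ given the other spins $s_{-v}$. This update is monotone in the configuration and in the fields.

A \emph{cluster move} is a Swendsen-Wang update of the signs that keeps the magnitudes $r_v=|s_v|$ fixed \cite{SW,BT}. Independently, open each edge with $s_us_v>0$ with probability $1-e^{-2J_{uv}s_us_v}$, and \emph{anchor} each site with $s_v>0$ with probability $1-e^{-2h_vs_v}$. Let $\omega$ record the open edges and the anchors. The \emph{clusters} are the components formed by the open edges on the sites with nonzero spin. A cluster is \emph{free} if it has no anchored site. The move flips each free cluster independently with probability $1/2$.

The \emph{Glauber dynamics with cluster moves} makes a Glauber step or a cluster move, each with probability $1/2$. It is reversible and positive semidefinite. Its Dirichlet form is $\frac1{2n}\cG+\frac12\cS$, where
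\[ \cG(f)=\sum_{v}\E\Var(f\mid s_{-v}),\qquad \cS(f)=\E\Var(f\mid r,\omega). \]
The mixing time of a chain $P$ is
\[ t_{mix}(\ve)=\min\{t:\max_s\|P^t(s,\cdot)-\mu\|_{TV}\le\ve\}. \]
For a reversible positive semidefinite chain it is at most $\lceil\mathrm{gap}^{-1}\log(1/(\ve\mu_{\min}))\rceil$ \cite[Chapter 12]{LPW}.

Fields can be removed by adding a \emph{ghost} site $\mathfrak g$ with the Ising law and $J_{\mathfrak gv}=h_v$. In the zero-field model on $\bar V=V\cup\{\mathfrak g\}$, the configuration $(s_{\mathfrak g}s_v)_{v\in V}$ has law $\mu$, and anchors become open edges to $\mathfrak g$. This graph has $m$ edges.

The next lemma is the contraction criterion. For the random-cluster model, with $g$ the number of open edges, this approach is due to \cite{FGZ}.

\begin{lemma}\label{lem:agg}
Let $\pi$ be a positive probability measure on a product of $N$ finite totally ordered sets, satisfying the lattice condition. Put $\cE(f,g)=\sum_i\E\Cov_i(f,g)$, where $\Cov_i$ is the covariance given all coordinates but the $i$th. Let $g$ be strictly increasing in each coordinate, and let $\tau\ge1$. If
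\[ \Cov(F,g)\le\tau\,\cE(F,g)\qquad\text{for all increasing }F, \]
then $\Var f\le\tau\,\cE(f,f)$ for all $f$.
\end{lemma}

\begin{proof}
The Glauber dynamics $P$ of $\pi$ is monotone, so it maps increasing functions to increasing functions. For increasing $F$,
\[ \Cov(PF,g)=\Cov(F,g)-N^{-1}\cE(F,g)\le\Big(1-\frac1{N\tau}\Big)\Cov(F,g). \]
Let $\hat1$ and $\hat0$ be the top and bottom states. Iterate the inequality with $F=\one_{\hat1}/\pi(\hat1)$ and with $F=-\one_{\hat0}/\pi(\hat0)$, and add. By reversibility,
\[ P^tg(\hat1)-P^tg(\hat0)\le\Big(1-\frac1{N\tau}\Big)^t\big(g(\hat1)-g(\hat0)\big). \]
Since $g$ is strictly increasing, the monotone coupling of all starting states has failed to coalesce by time $t$ with probability at most a constant times $(1-1/(N\tau))^t$. Hence every nontrivial eigenvalue of $P$ is at most $1-1/(N\tau)$, which is the assertion.
\end{proof}

\section{Aggregate Contraction for the Magnitudes} \label{sec:cov}

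In this section $\rho$ is ultra sub-Gaussian, and we work with the zero-field model on $\bar V$. Write $H(s)=\sum J_{uv}s_us_v$ for its interaction. Our goal is to verify the hypothesis of Lemma \ref{lem:agg} for the law $\pi$ of $r=(r_v)_{v\in V}$, with $g=\sum_v r_v^2$.

Let $\bar\rho$ be the law of $|s|$ under $\rho$. We define measures $\nu_j$ on pairs $(r,s)$. The measure $\nu_0$ is the law of $(|s|,s)$, and for $j\ge1$,
\[ \nu_j(r,ds)=\bar\rho(r)\,\frac r2\,\frac1{(j-1)!}\Big(\frac{r^2-s^2}2\Big)^{j-1}\one_{\{|s|<r\}}\,ds. \]
For any function $F$ and any smooth $f$,
\begin{equation}\label{eq:ibp}
\int F(r)\,sf(s)\,d\nu_j=\int F(r)f'(s)\,d\nu_{j+1}.
\end{equation}
For $j=0$ this is the fundamental theorem of calculus, and for $j\ge1$ it is an integration by parts. By induction on $j$,
\begin{equation}\label{eq:mom}
\int s^{2i}\,d\nu_j=(2i-1)!!\,b_{i+j}.
\end{equation}
At the ghost we make the same definitions with the Ising law.

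For $k\in\{0,1,2,\dots\}^{\bar V}$ put
\[ Z_k[f]=\int f(r,s)\,e^{H(s)}\prod_v\nu_{k_v}(dr_v,ds_v),\qquad \la f\ra_k=\frac{Z_k[f]}{Z_k[1]}. \]
Then $\la\cdot\ra_0$ is the Gibbs measure. We write $e_v$ for the unit vector at $v$.

Under $\nu_j$ we can write $s=\sigma rq$ with three independent factors, where $\sigma$ is a uniform sign and $q\in[0,1]$. Indeed $q=1$ if $j=0$, and otherwise $q$ has density proportional to $(1-q^2)^{j-1}$. So under $\la\cdot\ra_k$ the vector $(r,q)$ has a density, with respect to a product measure, proportional to the Ising partition function with couplings $J_{uv}r_uq_ur_vq_v$. By Griffiths' inequalities, the logarithm of this function has nonnegative first and second derivatives in the couplings. It therefore has nonnegative mixed derivatives in $(r,q)$. Thus $(r,q)$ satisfies the lattice condition, and in particular so does $\pi$.

The next lemma is the only place where \eqref{eq:usg} is used.

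\begin{lemma}\label{lem:deplete}
Let $F=F(r)$ be increasing and not depend on $r_v$. Then $\la F\ra_{k+e_v}\le\la F\ra_k$ for every $k$.
\end{lemma}

\begin{proof}
Put $j=k_v$, and $t_u=r_uq_u$ for $u\ne v$. For fixed $t$, integrate $e^H$ over the variables at $v$ and over the signs at the other sites. Let $R(t)$ be the result with $\nu_{j+1}$ at $v$, divided by the result with $\nu_j$. Then $\la F\ra_{k+e_v}=\la FR\ra_k/\la R\ra_k$. By the FKG inequality it suffices to show that $R$ is decreasing. We may assume that $v$ has a neighbor and, by continuity, that all $t_u>0$.

Apply \eqref{eq:fk} on $\bar V\setminus\{v\}$. With $\theta_{uu'}=\tanh(J_{uu'}t_ut_{u'})$ and $c_u=J_{uv}t_u$, it gives
\[ R=\frac{\sum_\omega B_\theta(\omega)2^{\cyc(\omega)}\Psi_{j+1}(\omega,c)}{\sum_\omega B_\theta(\omega)2^{\cyc(\omega)}\Psi_j(\omega,c)},\qquad
\Psi_j(\omega,c)=\int\prod_C\cosh(s\,c(C))\,d\nu_j. \]
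Both $\theta$ and $c$ increase with $t$.

\emph{Step 1: $\Psi_{j+1}/\Psi_j$ is decreasing in $\omega$ and in $c$.}
Expand $\prod_C\cosh(s\,c(C))=\sum_iw_is^{2i}$. By \eqref{eq:mom}, the ratio $\Psi_{j+1}/\Psi_j$ is the average of $b_{i+j+1}/b_{i+j}$ with weights proportional to $w_i(2i-1)!!\,b_{i+j}$. By \eqref{eq:usg}, the averaged sequence is decreasing in $i$. Say that $w'$ \emph{dominates} $w$ if $w_iw'_{i'}\ge w_{i'}w'_i$ for all $i<i'$. Replacing $w$ by a dominating sequence can only lower the average. So it suffices to show that increasing one $c(C)$, or merging two components, produces a dominating sequence.

Log-concave sequences without internal zeros are closed under convolution. Convolution with such a sequence preserves domination, by the Cauchy-Binet formula \cite{Kar}. The coefficients $x^{2i}/(2i)!$ of $\cosh(xs)$ form such a sequence. We may therefore ignore the components that do not change. Now for $x'\ge x\ge0$, the coefficients of $\cosh(x's)$ dominate those of $\cosh(xs)$. Also, the coefficients of $\cosh((x+x')s)$ dominate those of $\cosh(xs)\cosh(x's)$, because the latter are
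\[ \frac{(x+x')^{2i}+(x-x')^{2i}}{2\,(2i)!}. \]

\emph{Step 2: averaging over $\omega$.}
We have $R=\int(\Psi_{j+1}/\Psi_j)\,dQ$, where $Q$ is the probability measure on pairs $(\omega,p)$ proportional to
\[ B_\theta(\omega)\,2^{\cyc(\omega)}\prod_C\cosh(p\,c(C))\ \nu_j(|s|\in dp). \]
Opening an edge multiplies $2^{\cyc(\omega)}\prod_C\cosh(p\,c(C))$ by $2$ if the edge closes a cycle. If it joins components $C$ and $C'$, the factor is $1+\tanh(p\,c(C))\tanh(p\,c(C'))\le2$. This factor is increasing in the other edges and in $p$, so $Q$ satisfies the lattice condition.

The logarithmic derivative of the weight with respect to $\theta_e$ is increasing in $\omega$. With respect to $c_u$ it is $p\tanh(p\,c(C_u))$, where $C_u$ is the component of $u$, and this is increasing in $(\omega,p)$. Hence $Q$ is stochastically increasing in $\theta$ and $c$. Together with Step 1, this shows that $R$ is decreasing.
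\end{proof}

For a function $F(r)$, let $F^v$ be obtained by setting $r_v=1$, and put $D_vF=F^v-F$. If $F$ is increasing, then $D_vF\ge0$, and Lemma \ref{lem:deplete} gives $\la F\ra_{k+e_v}\le\la F^v\ra_{k+e_v}\le\la F^v\ra_k$. That is,
\begin{equation}\label{eq:step}
\la F\ra_{k+e_v}-\la F\ra_k\le\la D_vF\ra_k.
\end{equation}
Note that $D_{\mathfrak g}F=0$.

\begin{thm}\label{thm:cov}
For every increasing function $F$ of the magnitudes and all $x,y\in V$,
\[ \Cov(F,s_xs_y)\le\sum_{z\in V}\big(\one_{\{z=x\}}+L\big)\,\E[D_zF]. \]
\end{thm}

\begin{proof}
For any function $f=f(r)$ and any $x,y\in\bar V$, formula \eqref{eq:ibp} at the site $x$ gives
\[ Z_k[fs_xs_y]=\one_{\{x=y\}}Z_{k+e_x}[f]+\sum_uJ_{xu}Z_{k+e_x}[fs_us_y]. \]
For a walk $\gamma=(\gamma_0,\dots,\gamma_l)$ in $\bar V$ with $l\ge0$, put
\[ J_\gamma=\prod_{i=1}^lJ_{\gamma_{i-1}\gamma_i},\qquad[\gamma]=\sum_{i=0}^le_{\gamma_i},\qquad[\gamma)=[\gamma]-e_{\gamma_l}. \]
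Iterating yields
\begin{equation}\label{eq:walk}
Z_k[fs_xs_y]=\sum_{\gamma:x\to y}J_\gamma\,Z_{k+[\gamma]}[f].
\end{equation}
Indeed, $\nu_j$ has total mass $b_j\le1/j!$. So the terms of length $l$, and the remainder after $l$ iterations, are $O(A^l/l!)$ for some $A$ depending on the system.

Apply \eqref{eq:walk} with $k=0$ to $f=F-\la F\ra_0$:
\[ Z_0[1]\Cov(F,s_xs_y)=\sum_{\gamma:x\to y}J_\gamma Z_{[\gamma]}[1]\,\big(\la F\ra_{[\gamma]}-\la F\ra_0\big). \]
Telescope the last difference along $\gamma$. By \eqref{eq:step}, an initial segment $\alpha$ of $\gamma$ that ends at $z$ contributes at most $\la D_zF\ra_{[\alpha)}$. If $\alpha':z\to y$ is the rest of $\gamma$, then $J_\gamma=J_\alpha J_{\alpha'}$ and $[\gamma]=[\alpha)+[\alpha']$. Summing over $\alpha'$ by \eqref{eq:walk}, we get
\begin{align*}
Z_0[1]\Cov(F,s_xs_y)&\le\sum_{z\in V}\sum_{\alpha:x\to z}J_\alpha\,\la D_zF\ra_{[\alpha)}\,Z_{[\alpha)}[s_zs_y]\\
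&\le\sum_{z\in V}\sum_{\alpha:x\to z}J_\alpha\,Z_{[\alpha)}[D_zF],
\end{align*}
because $|s_zs_y|\le1$ and $D_zF\ge0$. Now split off the last step of $\alpha$ and use \eqref{eq:walk} once more. The inner sum equals
\[ \one_{\{z=x\}}Z_0[D_zF]+\sum_{u\in\bar V}J_{uz}Z_0[s_xs_u\,D_zF]\le\big(\one_{\{z=x\}}+L\big)Z_0[D_zF]. \qedhere \]
\end{proof}

Let $a=\bar\rho(1)$. Let $\delta$ be the least value of $1-r^2$ over magnitudes $r<1$, with $\delta=1$ if there are none. Since $\cosh(rt)$ is increasing in $r\ge0$ for every $t$,
\begin{equation}\label{eq:top}
\mu(r_v=1\mid s_{-v})\ge a.
\end{equation}

\begin{cor}\label{cor:mag}
With $\tau=(1+nL)/(a\delta)$, every function $F$ of the magnitudes satisfies $\Var F\le\tau\sum_{v\in V}\E\Var(F\mid r_{-v})$.
\end{cor}

\begin{proof}
Let $F$ be increasing and $g=\sum_{x\in V}r_x^2$. Summing Theorem \ref{thm:cov} over $y=x$ gives $\Cov(F,g)\le(1+nL)\sum_z\E[D_zF]$. Let $p$ be the law of $r_z$ given $r_{-z}$. By \eqref{eq:top}, $p(1)\ge a$. Regarding $F$ as a function of $r_z$,
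\begin{align*}
\Cov_z(F,g)&=\sum_{r<r'}p(r)p(r')\big(F(r')-F(r)\big)(r'^2-r^2)\\
&\ge a\delta\sum_rp(r)\big(F(1)-F(r)\big).
\end{align*}
Hence $\E[D_zF]\le(a\delta)^{-1}\E\Cov_z(F,g)$, and Lemma \ref{lem:agg} applies.
\end{proof}

\section{Rapid Mixing with Cluster Moves} \label{sec:cluster}

Given the magnitudes, the signs form an Ising model, and we first bound its Swendsen-Wang relaxation time. Polynomial bounds of this kind are known \cite{GuoJ,FGW,FGZ}. We need one that is uniform over all edge weights, so we include a proof. It uses Aizenman's backbone \cite{Aiz}, the coupling of Grimmett and Janson \cite{GrJ}, and a comparison like Ullrich's \cite{Ull}.

\begin{lemma}\label{lem:ising}
For a zero-field ferromagnetic Ising model with $m$ edges, every function $f$ of the spins satisfies
\[ \Var f\le(m^2+m+1)\,\E\Var(f\mid\omega) \]
in the Edwards-Sokal coupling.
\end{lemma}

\begin{proof}
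Let $E$ be the edge set and $\cE$ the form of Lemma \ref{lem:agg} for $\phi$. Put $\nabla_eF(\omega)=F(\omega\cup e)-F(\omega\setminus e)$ and $\theta^\eta=\prod_{e\in\eta}\theta_e$. Say that an edge set has \emph{sources} $x,y$ if its vertices of odd degree are $\{x\}\triangle\{y\}$. For $A\subseteq E$, let $W_A(x,y)$ be the sum of $\theta^\eta$ over $\eta\subseteq A$ with sources $x,y$, and let $W_A$ be the sum over even $\eta\subseteq A$. The ratio $W_A(x,y)/W_A$ is a spin correlation, so it is at most $1$.

Let $\xi$ be an independent edge set with law $B_\theta$. A set $\omega$ has $2^{\cyc(\omega)}\one_{\{x\lr y\}}$ subsets with sources $x,y$. So for every $F$,
\begin{equation}\label{eq:gj}
\sum_{\eta\text{ with sources }x,y}\theta^\eta\,\E F(\eta\cup\xi)=W_E\,\phi(F\one_{\{x\lr y\}}).
\end{equation}

\emph{Step 1: for increasing $F$ and $x\ne y$ in one component of the graph,}
\begin{equation}\label{eq:conn}
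\Cov(F,\one_{\{x\lr y\}})\le2\sum_e\theta_e\,\phi(\one_{\{e\notin\omega\}}\nabla_eF).
\end{equation}
Choose $\eta$ with sources $x,y$, with probability proportional to $\theta^\eta$, and explore it from $x$. At the current vertex $z\neq y$, query the first unqueried edge $e=zz'$ in a fixed order, and move to $z'$ if $e\in\eta$. Stop on reaching $y$, which must happen by parity.

Let $A$ be the set of unqueried edges and $\gamma$ the set of edges found in $\eta$. Put $\Phi(\gamma,A)=\E F(\gamma\cup\eta_A\cup\xi)$, where $\eta_A$ is an even subset of $A$ chosen with weight $\theta^{\eta_A}$. By \eqref{eq:gj}, $\Phi$ starts at $\phi(F)$, and its final value has mean $\phi(F\mid x\lr y)$.

The law of $\eta_A\cup\xi$ is proportional to $B_\theta(\omega)2^{\cyc(\omega\cap A)}$. By the FKG inequality it is stochastically increasing in $A$, so $\Phi(\gamma,A\setminus e)\le\Phi(\gamma,A)$. Thus $\Phi$ can rise only when the queried edge is found, and then by at most
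\[ \E\big[\one_{\{e\notin\xi\}}\nabla_eF(\gamma\cup\eta_{A\setminus e}\cup\xi)\big]. \]
The probability of reaching the state $(\gamma,A)$ and then finding $e$ is
\[ \frac{\theta^\gamma\theta_eW_{A\setminus e}(z',y)}{W_E(x,y)}\le\frac{\theta^\gamma\theta_eW_{A\setminus e}}{W_E(x,y)}. \]
Fix $e$ and its endpoint $z$. For even $\eta'\subseteq A\setminus e$, the set $\gamma\cup\eta'$ avoids $e$ and has sources $x,z$. It determines $(\gamma,A)$, since we can replay the exploration until $e$ is queried. By \eqref{eq:gj}, the expected rise due to the pair $(e,z)$ is therefore at most
\[ \theta_e\,\frac{W_E}{W_E(x,y)}\,\phi(\one_{\{e\notin\omega\}}\nabla_eF). \]
Sum over $(e,z)$ and multiply by $\phi(x\lr y)=W_E(x,y)/W_E$ to get \eqref{eq:conn}.

\emph{Step 2: a Poincar\'e inequality for $\phi$.}
For $e=xy$, let $\hat\theta_e$ be the probability that $e$ is open given the other edges $\omega_{-e}$. It equals $2\theta_e/(1+\theta_e)$ if $x\lr y$ without $e$, and $\theta_e$ otherwise. Since $\hat\theta_e\ge\theta_e$, the right side of \eqref{eq:conn} is at most
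\[ 2\sum_e\phi\big(\hat\theta_e(1-\hat\theta_e)\nabla_eF\big)=2\,\cE(F,|\omega|). \]
Moreover $\hat\theta_e$ is an affine function of $\phi(x\lr y\mid\omega_{-e})$ with slope $\theta_e/(1+\theta_e)\le1/2$. Also $\Cov_e(F,\one_{\{x\lr y\}})\ge0$. Therefore
\[ \Cov(F,\hat\theta_e)\le\frac{\theta_e}{1+\theta_e}\Cov(F,\one_{\{x\lr y\}})\le\cE(F,|\omega|). \]
Summing $\Cov(F,\omega_e)=\E\Cov_e(F,\omega_e)+\Cov(F,\hat\theta_e)$ over $e$ gives $\Cov(F,|\omega|)\le(m+1)\cE(F,|\omega|)$. By Lemma \ref{lem:agg}, $\Var F\le(m+1)\cE(F,F)$ for all $F$.

\emph{Step 3: comparison.}
Take $F=\E[f\mid\omega]$. For $e=xy\notin\omega$, we have $\nabla_eF=0$ if $x\lr y$, and $\nabla_eF=\Cov(f,\sigma_x\sigma_y\mid\omega)$ otherwise. So $(\nabla_eF)^2\le\Var(f\mid\omega)$, and
\[ \cE(F,F)\le\sum_e\phi\big(\one_{\{e\notin\omega\}}(\nabla_eF)^2\big)\le m\,\E\Var(f\mid\omega). \]
Since $\Var f=\E\Var(f\mid\omega)+\Var F$, the lemma follows.
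\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $\rho$ be an ultra sub-Gaussian spin law, for example the BC law with $\beta\le\log4$. There is a constant $C$, depending only on $\rho$, such that on every graph, for all $J,h\ge0$ and all $f$,
\begin{equation}\label{eq:poincare}
\Var f\le C\,n^2(m+1)^2(1+L)\Big(\frac1n\cG(f)+\cS(f)\Big).
\end{equation}
Moreover, the Glauber dynamics with cluster moves satisfies
\[ t_{mix}(\ve)\le C\,n^2(m+1)^2(1+L)\big(n(1+L)+\log(1/\ve)\big). \]
\end{thm}

\begin{proof}
Let $\bar f=\E[f\mid r]$, so that $\Var f=\E\Var(f\mid r)+\Var\bar f$. Apply Lemma \ref{lem:ising} to the signs on $\bar V$, conditionally on $r$. This gives
\[ \E\Var(f\mid r)\le(m^2+m+1)\,\cS(f). \]

To bound $\Var\bar f$, fix $v\in V$. Let $s'$ be obtained from $s\sim\mu$ by resampling the spin at $v$. The function $\bar f^{\,v}$ depends only on $r_{-v}$, and it equals $\bar f(|s'|)$ when $|s'_v|=1$. By Jensen's inequality and \eqref{eq:top},
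\begin{align*}
\E\Var(\bar f\mid r_{-v})&\le\E\big(f(s)-\bar f^{\,v}\big)^2\le\frac1a\,\E\Big[\big(f(s)-\bar f^{\,v}\big)^2\one_{\{|s'_v|=1\}}\Big]\\
&\le\frac2a\,\E\big(f(s)-f(s')\big)^2+\frac2a\,\E\big(f(s')-\bar f(|s'|)\big)^2\\
&=\frac4a\,\E\Var(f\mid s_{-v})+\frac2a\,\E\Var(f\mid r).
\end{align*}
Summing over $v$ and using Corollary \ref{cor:mag},
\[ \Var f\le\frac{4\tau}a\,\cG(f)+\Big(1+\frac{2n\tau}a\Big)(m^2+m+1)\,\cS(f). \]
This proves \eqref{eq:poincare}. The mixing bound follows because $\mu_{\min}\ge\rho_{\min}^ne^{-2nL}$, where $\rho_{\min}$ is the smallest atom of $\rho$.
\end{proof}

\begin{cor}\label{cor:fpras}
For a fixed ultra sub-Gaussian spin law with rational atoms and weights, there is a randomized algorithm that, given rational $J,h\ge0$, approximates $Z$ to relative error $\ve$ with probability at least $3/4$. Its running time is polynomial in the input length, $L$ and $1/\ve$.
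\end{cor}

\begin{proof}
Let $M=\lceil nL\rceil+1$, and let $Z_i$ be the partition function for $(iJ/M,ih/M)$. Then $Z_0=1$ and $Z_M=Z$. Each ratio $Z_{i+1}/Z_i$ is the mean, under the $i$th Gibbs measure, of a variable with values in $[e^{-1},e]$. Estimate it to relative error of order $\ve/M$ with samples from Theorem \ref{thm:main}.
\end{proof}

\section{Rapid Mixing without Cluster Moves} \label{sec:single}

In this section we consider the BC model with $\beta\le\log4$, under one of two hypotheses:
\begin{itemize}
\item[(A)] $h=0$ and $\chi\le\chi_0$;
\item[(B)] $h_v\ge h_0>0$ for all $v$.
\end{itemize}
Constants may depend on $\beta$, on an upper bound for $L$, and on $\chi_0$ or $h_0$. Let $\mu_\lambda$ be the Gibbs measure with fields $h_v+\lambda$.

We show that free clusters are small, so that Glauber steps can imitate a cluster move, and then lower $\lambda$ slowly to $0$. The imitation step is used for the Potts model in \cite{BGPZ}. The passage from a weak Poincar\'e inequality to convergence by annealing appears in \cite{HMRW}, and for the all-plus start in \cite{GG}; see also \cite{GS} on low-temperature sampling. For the Ising model under (A), sharper bounds are known \cite{DSS,BD}.

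\begin{lemma}\label{lem:tail}
Under {\rm(A)} or {\rm(B)}, for all $\lambda\ge0$ and $k\ge1$, the expected number of free clusters with more than $k$ sites under $\mu_\lambda$ is at most $Cne^{-ck}$.
\end{lemma}

\begin{proof}
A free cluster is equally likely to have either sign, so it suffices to count plus clusters. Given the spins and the open edges, a plus cluster $C$ is free with probability $\exp(-2\sum_{v\in C}(h_v+\lambda))$. This settles (B), and also (A) for $\lambda\ge\lambda_0$, whatever the constant $\lambda_0>0$. So assume (A) and $\lambda\le\lambda_0$, with $\lambda_0$ to be chosen.

Consider any model obtained by removing sites or lowering couplings, with arbitrary nonnegative fields. By Theorem \ref{thm:ghs} and Griffiths' inequalities, its covariances are nonnegative and satisfy $\sum_y\Cov(s_x,s_y)\le\chi_0$. We draw three consequences. Here ``magnetization'' means the expected sum of the spins.
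\begin{itemize}
\item[(i)] Changing one field by $t$ changes the magnetization by at most $\chi_0|t|$.
\item[(ii)] The magnetization lies between its conditional values given $s_v=0$ and given $s_v=1$, by Griffiths' inequalities and monotonicity. By (i), these two values differ by at most $1+L\chi_0$.
\item[(iii)] Let $\cM(W)$ be the magnetization of the model induced on $W\subseteq V$ with uniform field $\lambda$. Then $\cM(W)-\cM(W\setminus v)\le C_1\lambda$, where $C_1=\chi_0+2L\chi_0^2$.
\end{itemize}
To prove (iii), turn off the couplings at $v$ continuously. Throughout, $\E s_u\le\chi_0\lambda$ for every $u$. By Theorem \ref{thm:ghs}, the derivative of the magnetization in $J_{uv}$ is
\[ \sum_y\Cov(s_us_v,s_y)\le\sum_y\big(\E s_u\Cov(s_v,s_y)+\E s_v\Cov(s_u,s_y)\big)\le2\chi_0^2\lambda. \]
Removing the isolated site $v$ costs at most a further $\chi_0\lambda$.

Now condition on $s_x=1$ and explore the cluster of $x$. We keep a set $A$ of sites known to have spin $1$, initially $\{x\}$, and a set $B$ of sites known to have spin $0$, initially empty. Take the sites $u\in A$ in order of discovery, and test in turn each edge $uv$ with $v\notin A\cup B$. Given the spins, the test succeeds with probability $1-e^{-J_{uv}(1+s_v)}\le2J_{uv}$. When $s_v=1$, we let success mean that the edge is open. After a success, reveal $s_v\in\{0,1\}$ and add $v$ to $B$ or $A$. If the exploration runs to the end, $A$ is the cluster of $x$.

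A failure multiplies the weight by $e^{-J_{uv}(1+s_v)}$, which cancels the interaction along $uv$. So, given the history, the unrevealed spins form a BC model on $V\setminus(A\cup B)$ with fields at least $\lambda$.

Let $S_t$ be the conditional expectation of $\sum_{y\in V}s_y$ after $t$ tests, and let $N_t$ be the number of successes. Then $S_t$ is a martingale. By (i) and (ii), it moves by at most $\chi_0J_{uv}$ at a failure and by at most $1+L\chi_0$ at a success. By (iii) and (ii),
\[ S_t\ge|A|+\cM(V)-C_1\lambda(N_t+1),\qquad S_0\le\cM(V)+1+L\chi_0. \]
Assume $C_1\lambda_0\le1$, and put $D=2+L\chi_0$ and $Y_t=S_t-S_0+C_1\lambda N_t$. Then $Y_t\ge|A|-D$.

At a test of $uv$, the increment of $Y$ is at most $D$ in absolute value. Its conditional mean is at most $2C_1\lambda J_{uv}$, and its conditional second moment is at most $C_2J_{uv}$ for a constant $C_2$. So for $0<\alpha\le1/D$, the conditional mean of $e^{\alpha(Y_{t+1}-Y_t)}$ is at most $\exp(\alpha J_{uv}(2C_1\lambda+C_2\alpha))$. Choose $\alpha$ and $\lambda_0$ so that $L(2C_1\lambda_0+C_2\alpha)\le1/2$.

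Stop when $|A|=k$ or the exploration ends. The tested edges have total coupling at most $Lk$, so $\E e^{\alpha Y}\le e^{\alpha k/2}$ at the stopping time. Hence $|A|$ reaches $k$ with probability at most $e^{\alpha D-\alpha k/2}$. Summing over $x$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:imitate}
Under {\rm(A)} or {\rm(B)}, for all $\lambda\ge0$, $k\ge1$ and $f$, the forms of $\mu_\lambda$ satisfy
\[ \cS(f)\le C^k\,\cG(f)+Cne^{-ck}\|f\|_\infty^2. \]
\end{lemma}

\begin{proof}
Let $s^U$ be $s$ with the spins in $U$ flipped. By the Efron-Stein inequality for the signs of the free clusters,
\[ \cS(f)\le\frac12\,\E\sum_{U}\big(f(s^U)-f(s)\big)^2, \]
where $U$ ranges over the minus clusters. Lemma \ref{lem:tail} bounds the contribution of those with $|U|>k$.

Given $s$, a set $U$ of minus sites is a cluster with probability at most $t(U)=\sum_T\prod_{e\in T}2J_e$, where $T$ ranges over the spanning trees of $U$. There are at most $4^j$ rooted plane trees with $j$ vertices. So for each $v$,
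\[ \sum_{U\ni v,\ |U|\le k}t(U)\le\sum_{j\le k}4^j(2L)^{j-1}\le C^k. \]
For $|U|\le k$, flip the sites of $U$ one at a time in a fixed order. Let $s'$ be the configuration just before $v$ is flipped. The fields are nonnegative, so $\mu_\lambda(s)\le e^{2Lk}\mu_\lambda(s')$. For fixed $U$ and $v$, the map $s\mapsto s'$ is injective. By the Cauchy-Schwarz inequality, the small clusters contribute at most
\[ ke^{2Lk}C^k\sum_v\sum_{s':\,s'_v=-1}\mu_\lambda(s')\big(f(s'^{\{v\}})-f(s')\big)^2. \]
A Glauber update chooses $+1$ with probability bounded below uniformly in $\lambda\ge0$. Hence the double sum is at most a constant times $\cG(f)$.
\end{proof}

\begin{thm}\label{thm:glauber}
Consider the Glauber dynamics $P$ of the BC model with $\beta\le\log4$ on any graph with $n\ge2$ sites, and let $0<\ve<1/2$.

{\rm(a)} Under {\rm(A)}, $t_{mix}(\ve)\le(n/\ve)^C$, where $C=C(\beta,L,\chi_0)$.

{\rm(b)} Under {\rm(B)}, the chain started from the all-plus state $\one$ satisfies $\|P^t(\one,\cdot)-\mu\|_{TV}\le\ve$ for $t\ge(n/\ve)^C$, where $C=C(\beta,L,h_0)$.
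\end{thm}

\begin{proof}
Put $\ve'=\ve/(4n)$ and $\lambda_i=i/n$. Choose $M=O(n\log(n/\ve))$ so that $\mu_{\lambda_M}(\one)\ge1-\ve'/2$. Combine \eqref{eq:poincare} with Lemma \ref{lem:imitate}, taking $k$ to be a large multiple of $\log(n/\ve)$. For every $i<M$ and every $f$ with $0\le f\le e^2$, we get under $\mu_{\lambda_i}$
\begin{equation}\label{eq:weak}
\Var f\le(n/\ve)^C\,\cG(f)+\tfrac12(\ve'/M)^2.
\end{equation}

Let $P_i$ be the Glauber dynamics of $\mu_{\lambda_i}$, and let $f_t=P_i^t(\mu_{\lambda_{i+1}}/\mu_{\lambda_i})$. Then $0\le f_t\le e^2$. Since $P_i$ is positive semidefinite, $\Var f_{t+1}\le\Var f_t-\cG(f_t)/n$. Hence for every $T$ some $t<T$ has $\cG(f_t)\le ne^4/T$. By \eqref{eq:weak}, a suitable $T=(n/\ve)^{O(1)}$ gives $\Var f_T\le(\ve'/M)^2$. That is,
\[ \|\mu_{\lambda_{i+1}}P_i^T-\mu_{\lambda_i}\|_{TV}\le\ve'/(2M). \]
So if we start from $\one$ and run $P_{M-1},\dots,P_0$ for $T$ steps each, the final law is within $\ve'$ of $\mu$.

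By monotonicity, this process dominates the Glauber dynamics $X$ of $\mu$ started from $\one$. In turn, $X$ dominates a stationary copy $X'$. At time $MT$ we therefore have $\E\sum_v(X_v-X'_v)\le2n\ve'=\ve/2$, so $X\ne X'$ with probability at most $\ve/2$. This proves (b). Under (A), symmetry gives the same estimate for the all-minus start. Every other start lies between these two, and (a) follows.
\end{proof}

\section{Slow Mixing and Hardness} \label{sec:slow}

Now fix $\beta>\log4$, and let $\kappa_*$, $z$ and $I$ be as in Theorem \ref{thm:eot}. By the \emph{clique} we mean the BC model on $N$ sites with all couplings $\kappa/N$ and a uniform field $h$. For a probability vector $\ell=(\ell_{-1},\ell_0,\ell_1)$, put
\[ x=\ell_1-\ell_{-1},\qquad\Phi(\ell)=\sum_j\ell_j\log\frac{\ell_j}{\rho_\beta(j)}-\frac{\kappa_*}2x^2. \]
By Stirling's formula, the configurations with empirical distribution $\ell$ have total unnormalized weight
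\begin{equation}\label{eq:types}
\exp\Big(-N\Big[\Phi(\ell)-\frac{\kappa-\kappa_*}2x^2-hx\Big]+O(\log N)\Big),
\end{equation}
uniformly for bounded $\kappa$. There are at most $(N+1)^2$ such $\ell$.

For fixed $x$, the minimum of $\Phi$ is $I(x)$, and it is attained only at an exponential tilt of $\rho_\beta$. So $\Phi\ge0$ has exactly three zeros: $\rho_\beta$ itself, and its tilts $\ell^\pm$ with means $\pm z$. These satisfy $\ell_0^\pm<\rho_\beta(0)$. Each zero is within $O(1/N)$ of an empirical distribution at which $\Phi=O(1/N)$.

The zero-field case of part (b) below is essentially the slow mixing result of \cite{KOT}, and part (a) follows the idea of \cite{GoreJ}.

\begin{thm}\label{thm:slow}
Let $\beta>\log4$. There is $c>0$ such that the following hold for large $N$.

{\rm(a)} On the clique with $\kappa=\kappa_*$ and $h=0$, the Glauber dynamics with cluster moves has $t_{mix}(1/4)\ge e^{cN}$.

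{\rm(b)} There are $\kappa<\kappa_*$ and $h_0>0$ with the following property. The zero-field susceptibility of the clique is bounded in $N$. Yet for every $h\in[0,h_0]$, the Glauber dynamics started from $\one$ stays at total variation distance $1-o(1)$ from equilibrium for $e^{cN}$ steps.
\end{thm}

\begin{proof}
(a) Fix $q$ strictly between $\ell_0^\pm$ and $\rho_\beta(0)$. By \eqref{eq:types}, both $\{\ell_0>q\}$ and its complement have probability at least $N^{-C}$. The set $\{|\ell_0-q|\le1/N\}$ has exponentially small probability. A cluster move does not change $\ell_0$, and a Glauber step changes it by at most $1/N$. The bottleneck bound \cite[Chapter 7]{LPW} gives the claim.

(b) Fix $0<\eta<\min\{I(z/2),\kappa_*\}$, and put $\kappa=\kappa_*-\eta$ and $h_0=\eta z/8$. Let $S=\sum_vs_v$. Under the product measure, Chernoff's bound and $I\ge0$ show that $|S|\ge t\sqrt N$ has probability at most $2e^{-\kappa_*t^2/2}$. In zero field the Gibbs density is at most $e^{\kappa S^2/(2N)}$, because $Z\ge1$. So $\chi=\E S^2/N$ is bounded.

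For $0\le h\le h_0$, the bracket in \eqref{eq:types} is $\Phi+\eta x^2/2-hx$. It vanishes at $\rho_\beta$ and is at least $\eta z^2/16$ when $x\ge z/2$. So $A=\{x>z/2\}$ has exponentially small probability. The bracket is at most $\eta/2$ at $\ell^+$, and at least $I(z/2)>\eta$ when $x=z/2$. Hence the chain started from $\mu(\cdot\mid A)$ leaves $A$ within $t$ steps with probability at most $te^{-c'N}$, for some $c'>0$. The event $A$ is increasing, so by monotonicity the same holds for the chain started from $\one$.
\end{proof}

The last theorem shows that the obstruction is not particular to these chains. As in the work of Goldberg and Jerrum \cite{GolJ}, a clique at its first-order transition serves as a gadget.

\begin{thm}\label{thm:hard}
Let $\beta>\log4$, with $e^\beta$ rational. If the BC partition function has an FPRAS on instances with $h=0$, rational couplings and $L\le\kappa_*+1$, then there is an FPRAS for counting independent sets in bipartite graphs.
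\end{thm}

\begin{proof}
\emph{Tuning a clique.} Take $h=0$ and fix a rational $z_0\in(0,z)$. Define the \emph{phase} $\varphi$ of a clique to be the sign of $x$ if $|x|>z_0$, and $0$ otherwise. Let $u_N(\kappa)$ be the probability that $\varphi\ne0$.

By \eqref{eq:types}, the odds $u_N/(1-u_N)$ are at most $N^Ce^{-Ndz_0^2/2}$ at $\kappa=\kappa_*-d$. They are at least $N^{-C}e^{Nd(z^2-z_0^2)/2}$ at $\kappa=\kappa_*+d$. The function $u_N$ is $N$-Lipschitz. It can be evaluated to polynomially many digits in time polynomial in $N$, by summing over $\ell$. So bisection finds a rational $\kappa_N$ with $|u_N(\kappa_N)-2/3|\le1/N$, and the bounds on the odds force $|\kappa_N-\kappa_*|=O(\log N/N)$. At $\kappa_N$ each of the three phases has probability $1/3+O(1/N)$.

The function $I$ is continuous on $[-1,1]$ and real-analytic on $(-1,1)$, so its zeros have finite order. Thus $I(x)\ge c\,\mathrm{dist}(x,\{0,\pm z\})^p$ for some $p\ge1$. With $\alpha=1/(2p)$, formula \eqref{eq:types} shows that at $\kappa_N$,
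\begin{equation}\label{eq:conc}
|x-z\varphi|\le N^{-\alpha}\qquad\text{except with probability }N^Ce^{-c\sqrt N}.
\end{equation}
From $\frac32\E x^2$ we can therefore compute a rational $\zeta=z^2+O(N^{-\alpha})$. We can also compute the partition function $Z_N$ of this clique to high precision.

\emph{The reduction.} Let $\Gamma$ be a bipartite graph with parts $U,W$ and $n\ge2$ vertices, and let $i(\Gamma)$ be its number of independent sets. Let $\ve\in(0,1/2)$. Direct the edges from $U$ to $W$. Add a new vertex $o$, with an arc to $o$ from every other vertex. Put $M=\lceil2n+\log(1/\ve)\rceil$ and $N=\lceil(n/\ve)^C\rceil$, for a large constant $C$.

Replace each of the $n+1$ vertices by a clique with $\kappa=\kappa_N$. For each arc $u\to w$, do two things:
\begin{itemize}
\item couple every site of clique $u$ to every site of clique $w$ with strength $M/(\zeta N^2)$;
\item lower every coupling inside clique $u$ by $2M/(\zeta N^2)$.
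\end{itemize}
For large $C$ all couplings remain nonnegative, and $L\le\kappa_*+1$. The partition function of this instance satisfies
\[ \frac Z{Z_N^{n+1}}=\E\exp\Big(\frac M\zeta\sum_{u\to w}(x_ux_w-x_u^2)+O(Mn^2/N)\Big), \]
where the expectation is over independent cliques.

The exponent is always $O(Mn^2)$, which is much smaller than $\sqrt N$. So the event that \eqref{eq:conc} fails for some clique contributes at most $\ve3^{-n-1}$. Off this event, the exponent is $M\sum_{u\to w}(\varphi_u\varphi_w-\varphi_u^2)+O(Mn^2N^{-\alpha})$. Therefore
\[ \frac{3^{n+1}Z}{Z_N^{n+1}}=(1+O(\ve))\sum_{\varphi\in\{-1,0,1\}^{n+1}}\exp\Big(M\sum_{u\to w}(\varphi_u\varphi_w-\varphi_u^2)\Big)+O(\ve). \]

A term of this sum equals $1$ if every arc has $\varphi_u\in\{0,\varphi_w\}$. The other terms total at most $3^{n+1}e^{-M}=O(\ve)$. Among the terms equal to $1$, only the zero vector has $\varphi_o=0$. For each sign of $\varphi_o$, the map
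\[ \varphi\mapsto\{u\in U:\varphi_u\ne0\}\cup\{w\in W:\varphi_w=0\} \]
is a bijection from these terms to the independent sets of $\Gamma$. So
\[ 3^{n+1}Z/Z_N^{n+1}=(1+O(\ve))(1+2i(\Gamma)). \]
Since $i(\Gamma)\ge1$, an approximation of $Z$ to relative error $\ve$ gives $i(\Gamma)$ to relative error $O(\ve)$.
\end{proof}

To summarize, the two regions of the mean-field phase diagram persist on arbitrary graphs. For $\beta\le\log4$, including the tricritical value, the Glauber dynamics has no metastable traps while the susceptibility is bounded, and cluster moves give polynomial mixing at all couplings. For $\beta>\log4$, metastability can appear before the equilibrium transition, cluster moves can fail at the transition, and no FPRAS exists unless \#BIS has one.

\end{document}
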